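\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ade}{\mathbb{A}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Powers of ideal classes]{Powers of ideal classes, Gauss composition, and Duke's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, along a set of imaginary quadratic fields of density one, the Heegner points attached to $x, x^2, \dots, x^r$ become independent and uniformly distributed on the modular surface as $x$ runs over the class group. The same holds for every nondegenerate system of monomials in several ideal classes, uniformly under translation. In particular, for every $n$, each coset of the subgroup of $n$th powers equidistributes. This last statement is a consequence of the Cohen--Lenstra heuristic, and we prove it without any bound on $n$-torsion.
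\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The least nonzero value $m(Q)$ of a positive definite binary quadratic form $Q$ of discriminant $D$ is at most $\sqrt{|D|/3}$. By Duke's theorem \cite{Duke}, for $0 < t \le 1/2$, the proportion of classes with $m(Q) \le t\sqrt{|D|}$ tends to $6t/\pi$ as $D$ runs through the negative fundamental discriminants. The classes form a group under Gauss composition, and the simplest case of our work says that the powers of a class have independent minima.

\begin{thm*}
There is a set of negative fundamental discriminants of density one along which, for every $r \ge 1$ and all $t_1, \dots, t_r$ in $(0, 1/2]$, the proportion of classes $Q$ satisfying
\[m(Q^i) \le t_i \sqrt{|D|} \quad\text{for } 1 \le i \le r\]
tends to $\prod_{i \le r} (6t_i/\pi)$.
\end{thm*}

Even the distribution of a single power $Q^n$ is tied to the Cohen--Lenstra heuristic. The $n$th powers form a subgroup of the class group $\Cl(D)$ of index $|\Cl(D)[n]|$. Harcos and Michel proved equidistribution for cosets of subgroups whose index is at most a small power of $|D|$ \cite{HM}, and the generalized Riemann hypothesis allows index up to $|D|^{1/4 - \epsilon}$. Michel and Venkatesh conjectured that every subgroup of size at least $|D|^{\epsilon}$ should do \cite{MV}.

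If $n$ is a power of two, the index is small by genus theory, and the work of Smith determines the distribution of all the higher $2^k$-ranks \cite{Smith}. Powers of three are handled for almost all $D$ by the theorem of Davenport and Heilbronn \cite{DH}. For a general prime $\ell$, the heuristic predicts that $\Cl(D)[\ell]$ is usually tiny. But the method of Ellenberg and Venkatesh \cite{EV}, in the form given by Heath-Brown and Pierce \cite{HBP}, only bounds its average size by $|D|^{1/2 - 3/(2\ell + 2) + \epsilon}$. For $\ell \ge 7$, this leaves the subgroup of $\ell$th powers outside the range of the Riemann hypothesis.

We will show that the size of this subgroup does not matter. The full result is stated for systems of monomials.

\begin{defn*}
Let $Y = \mathrm{SL}_2(\Z)\backslash \mathbb{H}$ be the space of lattices in $\CC$ up to scaling by $\CC^{\times}$, and let $\lambda$ be its hyperbolic probability measure. For a negative fundamental discriminant $D$, let $z: \Cl(D) \to Y$ send an ideal of $\QQ(\sqrt{D}) \subset \CC$ to its underlying lattice.

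Let $M = (m_{ij})$ be an $r \times s$ integer matrix. Call $M$ \emph{separated} if its rows are nonzero and no two of them are equal up to sign. For $\sigma = (\sigma_1, \dots, \sigma_r)$ with entries in $\Cl(D)$, let $\mu(D, M, \sigma)$ be the distribution on $Y^r$ of
\[\Big(z\big(\sigma_i\, x_1^{m_{i1}} \cdots x_s^{m_{is}}\big)\Big)_{i \le r},\]
where $x_1, \dots, x_s$ are independent and uniform in $\Cl(D)$.
\end{defn*}

\begin{thm}
\label{thm:main}
There is a set $\mathscr{D}$ of density one in the negative fundamental discriminants such that, for every separated $r \times s$ matrix $M$ and every bounded continuous function $f$ on $Y^r$,
\[\lim_{\substack{D \to -\infty \\ D \in \mathscr{D}}}\ \max_{\sigma} \left| \int f \, d\mu(D, M, \sigma) - \int f \, d\lambda^{\otimes r} \right| = 0.\]
\end{thm}

The hypothesis on $M$ is necessary. When $\sigma$ is trivial, a zero row gives a constant coordinate, while two equal or opposite rows give coordinates that are equal or complex conjugate. The case $r = s = 1$ is the consequence of the Cohen--Lenstra heuristic discussed above.

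\begin{cor}
\label{cor:coset}
Fix $n \ge 1$. For each $D \in \mathscr{D}$, choose any coset of any subgroup of $\Cl(D)$ that contains the $n$th powers. These cosets equidistribute on $Y$ as $D \to -\infty$.
\end{cor}

These results fall well short of an analogue of Smith's theorem at odd primes, and we do not claim that they are as significant as that theorem. They give no new bound for $|\Cl(D)[\ell]|$, and they come with no rate of convergence. A bound $|\Cl(D)[\ell]| \ll_{\ell, \epsilon} |D|^{\epsilon}$ would give another proof of Corollary \ref{cor:coset} through \cite{HM}. On the other hand, our proof is unconditional, and the deepest fact about primes that it uses is Linnik's theorem.

The argument rests on two measure classification theorems of Einsiedler and Lindenstrauss \cite{EL08, EL19}. The use of joinings for coupled families of Heegner points is due to Aka, Einsiedler, and Shapira \cite{AES}, and was developed further by Khayutin \cite{Kha} and by Aka, Einsiedler, and Wieser \cite{AEW}. Blomer and Brumley gave an analytic approach under the Riemann hypothesis \cite{BB}. These are the closest earlier results that we know. In each of them, the equidistribution of the individual coordinates is an input supplied by a version of Duke's theorem. Here it has to be proved, and we do so by adapting the entropy argument of Bourgain and Lindenstrauss \cite{BL} and Lindenstrauss's treatment of measures invariant under the adelic diagonal torus \cite{Lin}.

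In Section \ref{sec:alg}, we lift our measures to an adelic quotient, where every split prime gives a symmetry, and we prove the algebraic lemmas that let us exploit these symmetries. Section \ref{sec:reg} shows that most discriminants have well distributed split primes at every scale. It deduces that no coset of the $n$th powers can concentrate in the cusp, which is a version of the Ellenberg--Venkatesh argument carried out at all heights. Section \ref{sec:ent} shows that almost every ergodic component of a limit measure has positive entropy. In Section \ref{sec:proofs}, we apply the classification theorems to prove Theorem \ref{thm:main_exp}, a form of the main theorem with an explicit condition on $D$.

\section{Algebraic tools}
\label{sec:alg}

The following conventions are in force throughout.
\begin{itemize}
\item $D$ is a negative fundamental discriminant, $K = \QQ(\sqrt{D})$, and $\mathcal{O}$ is the ring of integers of $K$. The letters $p, p', q, q'$ denote primes.
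\item $G = \mathrm{PGL}_2$ and $X = G(\QQ) \backslash G(\Ade)$. The group $G(\Ade)$ acts on $X$ on the right.
\item For $u \in \QQ_q^{\times}$, we write $a_q(u)$ for $\diag(u, 1) \in G(\QQ_q)$. These elements form a group $A_q$, and we put $a_q = a_q(q)$.
\item For an integer matrix $\gamma$, $\|\gamma\|$ is the largest absolute value of an entry. We call $\gamma$ \emph{primitive} if its entries have no common factor.
\item The \emph{height} $\hgt$ of a lattice in $\CC$ is its covolume divided by the squared length of its shortest nonzero vector. This is the imaginary part of its representative in the standard fundamental domain.
\end{itemize}

\subsection{Adelic lifts}
To $g = (g_{\infty}, g_f) \in \mathrm{GL}_2(\Ade)$ we attach the lattice
\[g_{\infty}^{-1}\big(\QQ^2 \cap g_f \widehat{\Z}^2\big) \subset \RR^2 = \CC.\]
This defines a continuous proper map $\pi: X \to Y$. We write $\hgt(x)$ for $\hgt(\pi(x))$.

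\begin{lem}
\label{lem:lift}
Suppose $M$ is a single column with entries $n_1, \dots, n_r$. Then $\mu(D, M, \sigma)$ is the image of a probability measure on $X^r$ that is invariant under
\[\big(a_q(u^{n_1}), \dots, a_q(u^{n_r})\big)\]
for every prime $q$ that splits in $K$ and every $u \in \QQ_q^{\times}$.
\end{lem}
\begin{proof}
A basis of $\mathcal{O}$ identifies $K$ with $\QQ^2$ and embeds $\Ade_K^{\times}$ in $\mathrm{GL}_2(\Ade)$. Define $g \in \mathrm{GL}_2(\Ade)$ as follows. The map $g_{\infty}^{-1}$ is the isomorphism $K \otimes \RR \to \CC$. At a split prime $q$, the columns of $g_q \in \mathrm{GL}_2(\Z_q)$ are the two nontrivial idempotents of $\mathcal{O} \otimes \Z_q$. At other primes, $g_q = 1$. For an idele $t$, the point $\pi(tg)$ is then the image under $z$ of the ideal class of $t$.

Choose ideles $s_i$ representing the $\sigma_i$, and push forward the Haar probability measure of the compact group $K^{\times}\Ade^{\times} \backslash \Ade_K^{\times}$ under $t \mapsto (s_i t^{n_i} g)_{i \le r}$. The result projects to $\mu(D, M, \sigma)$. The idele $t_u$ equal to $(u, 1)$ at $q$ and to $1$ elsewhere satisfies $t_u g = g\, a_q(u)$, so translating $t$ by $t_u$ gives the invariance.
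\end{proof}

\subsection{Classes of large height}
Let $\Psi(y)$ be the number of positive integers up to $y$ whose prime factors all split in $K$. The integer $1$ is counted.

\begin{lem}
\label{lem:seeds}
Let $n \ge 1$, and let $H$ be a coset of the $n$th powers in $\Cl(D)$. There is a set $\mathscr{S}$ of nonzero ideals of $\mathcal{O}$ such that, for all $y \ge 2$,
\[\big|\{x \in H \,:\, \hgt z(x) \ge y\}\big| = \sum_{\mathfrak{s} \in \mathscr{S}} \Psi\left(\Big(\frac{\sqrt{|D|}}{2y\, N\mathfrak{s}}\Big)^{1/n}\right).\]
\end{lem}
\begin{proof}
Call an ideal primitive if no integer greater than one divides it. A primitive ideal of norm $a$ has the form $a\Z + \frac{1}{2}(b + \sqrt{D})\Z$, and it is determined by the point $(b + \sqrt{D})/2a$ modulo $\Z$. By reduction theory, every class contains a primitive ideal whose point lies in the standard fundamental domain. Since $y \ge 2$, the classes of height at least $y$ therefore correspond bijectively to the primitive ideals of norm at most $\sqrt{|D|}/2y$.

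Choose a prime ideal $\mathfrak{q}$ over each split $q$. For $e \in \Z$, write $\mathfrak{q}^{[e]}$ for $\mathfrak{q}^e$ if $e \ge 0$ and for $\overline{\mathfrak{q}}^{\,-e}$ if $e < 0$. A primitive ideal is uniquely a squarefree product of ramified primes times $\prod_q \mathfrak{q}^{[e_q]}$. Let $\mathscr{S}$ be the set of primitive ideals with class in $H$ and with $-n \le e_q < n$ for all $q$.

Given $\mathfrak{s} \in \mathscr{S}$ and a product $k = \prod q^{k_q}$ of split primes, replace $e_q$ by $e_q + nk_q$ if $e_q \ge 0$, and by $e_q - nk_q$ otherwise. This multiplies the class by an $n$th power and the norm by $k^n$. Every primitive ideal with class in $H$ arises from exactly one pair $(\mathfrak{s}, k)$, and the formula follows.
\end{proof}

\subsection{Tubes and their translates}
Fix a prime $p$, an integer $n \ge 1$, and a compact set $\Omega \subset G(\RR)$.

\begin{defn}
For $m \ge 1$, let $U_m$ be the group of elements of $G(\widehat{\Z})$ whose component at $p$ is diagonal modulo $p^m$. For $k \in G(\widehat{\Z})$, the image $T$ of $\Omega \times kU_m$ in $X$ is called a \emph{tube of depth $m$ over $\Omega$}. To it we attach the ring
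\[R = \big\{\gamma \in \mathrm{M}_2(\Z) \,:\, k_p^{-1} \gamma k_p \text{ is diagonal modulo } p^m\big\}.\]
\end{defn}

We will bound the measure of a tube by finding many disjoint translates of it. The obstruction is a small element of $R$.

\begin{lem}
\label{lem:return}
There is a constant $C$ depending only on $\Omega$ with the following property. Suppose $q$ and $q'$ are distinct primes, different from $p$ and at most $t$, such that $Ta_q^n$ meets $Ta_{q'}^n$. Then $R$ contains a primitive nonscalar matrix $\gamma$ with $|\det \gamma| = (qq')^n$ and $\|\gamma\| \le Ct^n$.
\end{lem}
\begin{proof}
There is some $\gamma \in G(\QQ)$ whose real component lies in $\Omega\Omega^{-1}$ and whose finite component lies in $kU_m a_{q'}^n a_q^{-n} U_m k^{-1}$. Represent it by a primitive integer matrix. Comparing elementary divisors at each prime gives $|\det \gamma| = (qq')^n$, so $\gamma$ is not scalar. The component at $p$ shows that $\gamma \in R$, and the real component shows that $\|\gamma\| \le C|\det \gamma|^{1/2}$.
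\end{proof}

\begin{lem}
\label{lem:small}
Let $\gamma_0 \in R$ be nonscalar. Put $\rho = \|\gamma_0\|$, and let $\Delta$ be the discriminant of its characteristic polynomial.
\begin{enumerate}
\item Suppose $4C\rho t^n < p^m$. Then the sets $Ta_q^n$ are pairwise disjoint as $q$ runs over the odd primes $q \le t$ with $q \ne p$ and $\big(\frac{\Delta}{q}\big) = -1$.
\item Suppose $\Delta$ is a square, possibly zero, and $j \ge 0$ satisfies $3\rho p^j \le p^{m/2}$. Then, for one choice of sign, $\hgt(xa_p^{\pm j}) \gg_{\Omega} p^j/\rho^2$ for all $x \in T$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), suppose that the translates for $q$ and $q'$ meet, and take $\gamma$ from Lemma \ref{lem:return}. The matrix $\gamma\gamma_0 - \gamma_0\gamma$ is divisible by $p^m$ and has entries of size at most $4C\rho t^n$, so it is zero. Since $\gamma_0$ is not scalar, this gives $\gamma \in \QQ[\gamma_0]$. The ring $\Z_q[\gamma_0]$ is the ring of integers of the unramified quadratic extension of $\QQ_q$. It contains $\gamma$, and $q$ divides the norm $\det \gamma$, so $\gamma \in q\Z_q[\gamma_0]$. This contradicts primitivity.

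For (2), subtract an integer eigenvalue from $\gamma_0$ to get $\gamma_1 \in R$ of rank one with $\|\gamma_1\| \le 3\rho$. Lift $k_p$ to $\mathrm{GL}_2(\Z_p)$. The product of the diagonal entries of $k_p^{-1}\gamma_1k_p$ is divisible by $p^m$, so some column $w$ of $k_p$ has $\gamma_1 w \equiv 0$ modulo $p^{\lceil m/2 \rceil}$. Divide a nonzero row of $\gamma_1$ by its content, which is at most $3\rho$, to get a row $(c_1, c_2)$ that annihilates $w$ modulo $p^j$. The nonzero vector $(c_2, -c_1)$ then lies in
\[\Lambda = \Z^2 \cap \big(\Z_p w + p^j\Z_p^2\big),\]
a lattice of index $p^j$ in $\Z^2$.

Let $x \in T$ have real component $\omega \in \Omega$. As $j \le m$, the lattice $\omega^{-1}\Lambda$ represents $\pi(xa_p^j)$ if $w$ is the second column of $k_p$, and $\pi(xa_p^{-j})$ if $w$ is the first. This lattice has height $\gg_{\Omega} p^j/\rho^2$.
\end{proof}

\section{Regular discriminants}
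\label{sec:reg}

For $t \ge 4$, let $I(t)$ be the set of primes in $(t/2, t]$. For a nonsquare integer $\Delta$, let $I(\Delta, t)$ be the set of odd primes $q \le t$ with $\big(\frac{\Delta}{q}\big) = -1$. The latter condition defines a nonempty union of reduced classes modulo $4|\Delta|$.

The quantitative form of Linnik's theorem \cite[Corollary 18.8]{IK} states that $\psi(t; k, a) \gg t/(\varphi(k)\sqrt{k})$ whenever $(a, k) = 1$ and $t$ exceeds a fixed power of $k$. We can therefore fix an absolute constant $L \ge 10$ such that
\begin{equation}
\label{eq:linnik}
|I(\Delta, t)| \ge t^{3/4} \quad\text{whenever}\quad t \ge (2|\Delta|)^L.
\end{equation}

\begin{defn}
The \emph{test sets at scale $t$} are $I(t)$ and the sets $I(\Delta, t)$ with $\Delta$ a nonsquare and $(2|\Delta|)^L \le t$. For $B \ge 4$, we call $D$ \emph{$B$-regular} if, for every power of two $t$ with $B \le t \le |D|^{1/2}$, at least a third of the primes in each test set at scale $t$ split in $K$.
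\end{defn}

This section has two results. The first says that regularity is typical, and the second says that it keeps cosets out of the cusp.

\begin{prop}
\label{prop:reg}
The number of $D$ with $|D| \le N$ that are not $B$-regular is $O\big(NB^{-1/2} + N^{3/5}\big)$, with an absolute implied constant.
\end{prop}

\begin{prop}
\label{prop:cusp}
Let $D$ be $B$-regular, let $n \ge 1$, and let $H$ be a coset of the $n$th powers in $\Cl(D)$. Then, for $y \ge 2$,
\[\big|\{x \in H \,:\, \hgt z(x) \ge y\}\big| \ll_B y^{-1/(2n)}\, |H|.\]
\end{prop}

\subsection{Proof of Proposition \ref{prop:reg}}
Let $I$ be a test set at scale $t \le N^{1/2}$, so $|I| \gg t^{3/4}$. Put
\[W(D) = \sum_{q \in I} \Big(\frac{D}{q}\Big) \quad\text{and}\quad V(D) = \big|\{q \in I \,:\, q \mid D\}\big|.\]
The number of split primes in $I$ is $\frac{1}{2}(|I| + W(D) - V(D))$. If this is less than $|I|/3$, then $|W(D)|$ or $V(D)$ is at least $|I|/6$. Summing over all integers $D$ in $[-N, -1]$, and applying the P\'olya--Vinogradov inequality to the off-diagonal terms, we have
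\[\sum_D W(D)^2 \ll N|I| + |I|^2\, t\log t \quad\text{and}\quad \sum_D V(D) \ll N \log t.\]
So $I$ excludes $O(Nt^{-3/4}\log t + t \log t)$ discriminants. There are $O(t^{1/10})$ test sets at scale $t$. Summing over the powers of two in $[B, N^{1/2}]$ gives the proposition. \qed

\subsection{Proof of Proposition \ref{prop:cusp}}
In this proof, $k$ runs over the integers counted by $\Psi$. Put $S(y) = \sum_{k \le y} 1/k$. We claim that
\begin{equation}
\label{eq:cheb}
\frac{yS(y)}{\log 2y} \ll_B \Psi(y) \ll \frac{yS(y)}{\log 2y} \quad\text{for } 1 \le y \le |D|^{1/2}.
\end{equation}
Expanding $\log k$ in terms of the von Mangoldt function and using Chebyshev's bound, we get
\[\Psi(y)\log 2y = \sum_{k \le y} \log k + \sum_{k \le y} \log\frac{2y}{k} \le \sum_{k \le y} \Big(\psi(y/k) + \frac{2y}{k}\Big) \ll yS(y).\]
The lower bound is trivial for $y < 2B$. For $2B \le w \le |D|^{1/2}$, regularity shows that the sum of $\log q$ over the split primes $q \le w$ is $\gg w$. Hence, for $y \ge 2B$,
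\[\Psi(y)\log y \ge \sum_{k \le y}\ \sum_{\substack{q \le y/k \\ q \text{ split}}} \log q \gg yS(y/2B) \gg_B yS(y).\]
The last step uses $S(y/2B) \ge 1$ and $S(y) - S(y/2B) \le 1 + \log 2B$. This proves \eqref{eq:cheb}.

Since $S$ is increasing, it follows for $1 \le u \le y \le |D|^{1/2}$ that
\[\frac{\Psi(y/u)}{\Psi(y)} \ll_B \frac{\log 2y}{u \log(2y/u)} \ll u^{-1/2}.\]
If $u > y$, then $\Psi(y/u) = 0$. Thus $\Psi(y/u) \ll_B u^{-1/2}\Psi(y)$ for all $u \ge 1$ and $0 < y \le |D|^{1/2}$.

Now compare the sums in Lemma \ref{lem:seeds} at heights $y$ and $2$ term by term, taking $u = (y/2)^{1/n}$. The sum at height $2$ is at most $|H|$, and the proposition follows. \qed

\section{Entropy of limit measures}
\label{sec:ent}

We now isolate the properties of the lifted cosets that survive in the limit.

\begin{defn}
\label{def:adm}
Let $n \ge 1$, and let $\mathscr{P}$ be a set of primes that contains at least a third of each test set at scale $t$, for every sufficiently large power of two $t$. A probability measure $\nu$ on $X$ is \emph{$(n, \mathscr{P})$-admissible} if
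\begin{enumerate}
\item it is invariant under $a_q(u^n)$ for all $q \in \mathscr{P}$ and $u \in \QQ_q^{\times}$, and
\item $\nu\{x : \hgt(x) > y\} \ll y^{-1/(2n)}$ for $y \ge 2$.
\end{enumerate}
\end{defn}

For the rest of this section, fix such a measure $\nu$ and distinct primes $p, p' \in \mathscr{P}$.

\begin{prop}
\label{prop:tube}
There is a $\delta > 0$ depending only on $n$ such that, for every compact $\Omega \subset G(\RR)$ and every sufficiently large multiple $m$ of $3n$, each tube $T$ of depth $m$ over $\Omega$ satisfies $\nu(T) \le p^{-\delta m}$.
\end{prop}
\begin{proof}
Implied constants may depend on $\nu$, $n$, $p$, and $\Omega$, but not on $m$ or $T$. Let $t$ be the largest power of two with $t^n \le p^{m/2}$, and put $\rho_0 = t^{1/(4L)}$. Note that $\rho_0 \le p^{m/80}$. There are three cases.

Suppose first that $R$ has no nonscalar element $\gamma_0$ with $\|\gamma_0\| \le \rho_0$. Let $t_1$ be the largest power of two with $Ct_1^n \le \rho_0$. By Lemma \ref{lem:return}, the sets $Ta_q^n$ with $q \in \mathscr{P} \cap I(t_1)$ are disjoint. They all have measure $\nu(T)$, so
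\[\nu(T) \ll t_1^{-3/4}, \quad\text{where}\quad t_1 \gg p^{m/(8Ln^2)}.\]

Suppose next that such a $\gamma_0$ exists and that its discriminant $\Delta$ is not a square. We have $|\Delta| \le 8\rho_0^2$, so $I(\Delta, t)$ is a test set at scale $t$ once $m$ is large. We also have $4C\rho_0t^n < p^m$. By Lemma \ref{lem:small}(1), the sets $Ta_q^n$ with $q \in \mathscr{P} \cap I(\Delta, t)$ and $q \ne p$ are disjoint. Then \eqref{eq:linnik} gives $\nu(T) \ll t^{-3/4}$.

Suppose finally that $\Delta$ is a square. Lemma \ref{lem:small}(2) applies with $j = m/3$, and shows that one of the sets $Ta_p^{\pm j}$ consists of points of height greater than $p^{m/4}$. Since $n$ divides $j$, this set has measure $\nu(T)$. So $\nu(T) \ll p^{-m/(8n)}$.

In every case, $\delta = 1/(16Ln^2)$ works for large $m$.
\end{proof}

Put $G_S = G(\RR) \times G(\QQ_p) \times G(\QQ_{p'})$ and $\Gamma = G(\Z[1/pp'])$. The space $X_S = \Gamma \backslash G_S$ is the quotient of $X$ by $\prod_{q \ne p, p'} G(\Z_q)$. Write $\nu_S$ for the image of $\nu$ on it.

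\begin{prop}
\label{prop:entropy}
The measure $\nu_S$ has the following properties.
\begin{enumerate}
\item Almost every ergodic component of $\nu_S$ for $a = a_p^n$ has positive entropy.
\item For almost every point $\Gamma g$, there is no $\gamma \ne 1$ in $\Gamma$ with $g_p^{-1}\gamma g_p \in A_p$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a Borel set $\mathscr{F}$ of representatives for $G(\Z) \backslash G(\RR)$ inside a Siegel set. Each $x \in X$ has a unique representative $(\omega, k)$ in $\mathscr{F} \times G(\widehat{\Z})$. The representative of $xa$ is $(\gamma\omega, \gamma ka)$ for a unique $\gamma = \gamma(x) \in G(\QQ)$. This element is given by an integer matrix of determinant $\pm p^n$, and $\gamma\mathscr{F}$ meets $\mathscr{F}$. By the Siegel property \cite[\S 4]{Borel}, only finitely many matrices do this. Moreover, $\gamma(x)$ depends only on the image of $x$ in $X_S$. Its level sets thus form a finite partition $\xi$ of $X_S$.

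Let $\xi_J$ be the partition by the values of $\gamma(xa^i)$ for $-J \le i < J$. An atom of $\xi_J$ determines elements $\gamma_{+}, \gamma_- \in G(\QQ)$ such that $\gamma_{\pm} k a^{\pm J} \in G(\widehat{\Z})$ at each of its points. For two points of the same atom, the element $k^{-1}k'$ of $G(\widehat{\Z})$ therefore remains integral after conjugation by $a^{J}$ and by $a^{-J}$, so it lies in $U_{nJ}$. Consequently, the part of an atom where $\omega$ lies in a compact set $\Omega$ is contained in a single tube of depth $nJ$ over $\Omega$.

Suppose the ergodic components of entropy zero have total mass $3\epsilon > 0$. Choose $\Omega$ so that $\omega \in \Omega$ outside a set of measure $\epsilon$. By the Shannon--McMillan theorem, for large $J$, the atoms of $\xi_J$ of measure at least $p^{-\delta nJ/2}$ have total measure at least $2\epsilon$. There are at most $p^{\delta nJ/2}$ of them. Taking $J$ to be a large multiple of three, Proposition \ref{prop:tube} gives
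\[\epsilon \le p^{\delta nJ/2} \cdot p^{-\delta nJ}.\]
This is false for large $J$, which proves (1).

The condition in (2) does not depend on the representative $g$, so we may use $(\omega, k)$. Fix $\gamma \ne 1$. If $k_p^{-1}\gamma k_p$ is diagonal, then the columns of $k_p$ span the two eigenlines of $\gamma$. The points with this property and with $\omega \in \Omega$ are thus covered by two tubes of every depth, and they form a null set by Proposition \ref{prop:tube}. Taking a countable union over $\gamma$ and $\Omega$ gives (2).
\end{proof}

\section{Proofs of the main theorems}
\label{sec:proofs}

The results of the introduction will be deduced from the following statement.

\begin{thm}
\label{thm:main_exp}
Fix $B \ge 4$, and let $M$ be a column of nonzero integers $n_1, \dots, n_r$ with distinct absolute values. For any sequence of $B$-regular discriminants $D \to -\infty$ and any choices of $\sigma$, the measures $\mu(D, M, \sigma)$ converge weakly to $\lambda^{\otimes r}$.
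\end{thm}

\begin{proof}[Proof that Theorem \ref{thm:main_exp} implies Theorem \ref{thm:main}]
Let $M$ be separated. Choose $v \in \Z^s$ outside finitely many hyperplanes, so that the entries of $Mv$ are nonzero and have distinct absolute values. Replacing each $x_j$ by $x_jx^{v_j}$, with $x$ a further independent uniform class, does not change the distribution of $(x_1, \dots, x_s)$. Conditioning on the $x_j$ then writes $\mu(D, M, \sigma)$ as an average of measures $\mu(D, Mv, \sigma')$. Since the shifts in Theorem \ref{thm:main_exp} are arbitrary, the limit in Theorem \ref{thm:main} holds along the $B$-regular discriminants for each $B$.

Enumerate the pairs $(M, f)$ with $M$ separated and $f$ in a countable dense subset of $C_c(Y^r)$. Let $e_i(D)$ be the maximum in Theorem \ref{thm:main} for the $i$th pair, and put
\[e(D) = \sum_{i \ge 1} 2^{-i}\min(1, e_i(D)).\]
For $\epsilon > 0$, only finitely many $B$-regular $D$ have $e(D) > \epsilon$. Letting $B$ grow in Proposition \ref{prop:reg}, we see that $\{D : e(D) > \epsilon\}$ has density zero. Hence $e(D) \to 0$ along a set $\mathscr{D}$ of density one. Along $\mathscr{D}$, for any choices of $\sigma$, the measures converge vaguely to a probability measure, and so they converge weakly.
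\end{proof}

Corollary \ref{cor:coset} follows because each coset there is a disjoint union of cosets of the $n$th powers. For the theorem that opens the paper, take $M$ to be the column $(1, \dots, r)$. The point attached to $Q$ has height $\sqrt{|D|}/2m(Q)$, and the set where $\hgt \ge 1/(2t)$ has measure $6t/\pi$ and null boundary.

\subsection{Measure classification}
Keep the notation $G_S$, $\Gamma$, $X_S$ of Section \ref{sec:ent}. Let $G_v^+$ be the image of $\mathrm{SL}_2(\QQ_v)$ in $G(\QQ_v)$, and put
\[G^+ = G_{\infty}^+ \times G_p^+ \times G_{p'}^+, \qquad \Gamma^+ = \Gamma \cap G^+, \qquad X^+ = \Gamma^+ \backslash G^+.\]
The group $G^+$ is open, normal, and of finite index in $G_S$, and diagonal elements represent all its cosets. So $X_S$ is a finite union of $G^+$-orbits, each a translate of $X^+$ by a diagonal element. We state the two theorems we need in the cases where we use them.

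\begin{thm}[{\cite[Theorem 1.1]{EL08}}]
\label{thm:low}
Let $\eta$ be a probability measure on $X_S$ that is invariant under $A_p$ and recurrent under $G(\RR) \times G(\QQ_{p'})$. Suppose that almost every $A_p$-ergodic component has positive entropy for $a_p$. Suppose also that, for almost every $\Gamma g$, no $\gamma \ne 1$ in $\Gamma$ has $g_p^{-1}\gamma g_p \in A_p$. Then $\eta$ is $G_p^+$-invariant.
\end{thm}

\begin{thm}[{\cite[Theorem 1.4]{EL19}}]
\label{thm:join}
Let $n_1, \dots, n_r$ be nonzero integers. Let $\Z^2$ act on $(X^+)^r$ through the elements
\[\alpha = (a_p^{2n_1}, \dots, a_p^{2n_r}) \quad\text{and}\quad \alpha' = (a_{p'}^{2n_1}, \dots, a_{p'}^{2n_r}).\]
Suppose $\eta$ is an invariant ergodic probability measure whose marginals are all the Haar measure on $X^+$. Then $\eta$ is the homogeneous measure on a closed orbit $(\Gamma^+)^r Hg$, where $g \in (G^+)^r$ and $H$ has finite index in $\mathbf{H}(\RR \times \QQ_p \times \QQ_{p'})$ for some algebraic subgroup $\mathbf{H}$ of $G^r$ defined over $\QQ$.
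\end{thm}

We also use a standard consequence of strong approximation. A $G_p^+$-invariant probability measure on $X_S$ lifts to a measure on $G_S$ that is left invariant under both $\Gamma$ and $G_p^+$. The closure of $\Gamma G_p^+$ contains $G^+$, so the lift is a multiple of Haar measure on each coset of $G^+$. Thus every $G_p^+$-invariant measure is $G^+$-invariant. In particular, $G_p^+$ acts ergodically on each $G^+$-orbit. By the Howe--Moore theorem, so does $a_p^{2n}$ for every $n \ne 0$.

\begin{prop}
\label{prop:marginal}
If $\nu$ is $(n, \mathscr{P})$-admissible and $p, p' \in \mathscr{P}$ are distinct, then $\nu_S$ is $G^+$-invariant.
\end{prop}
\begin{proof}
The $n$th powers have finite index in $A_p$. Let $\overline{\nu}$ be the average of the translates of $\nu$ by coset representatives. It is $A_p$-invariant. It is also admissible, since these translations commute with every $A_q$ and change heights by a bounded factor. By Poincar\'e recurrence for $a_{p'}^n$, the measure $\overline{\nu}_S$ is recurrent under $G(\RR) \times G(\QQ_{p'})$. Proposition \ref{prop:entropy} supplies the other hypotheses of Theorem \ref{thm:low}. So $\overline{\nu}_S$ is $G_p^+$-invariant, and hence $G^+$-invariant.

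The measure $\nu_S$ is absolutely continuous with respect to $\overline{\nu}_S$, and its density is invariant under $a_p^{2n}$. By ergodicity, the density is constant on each $G^+$-orbit.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main_exp}}
It is enough to show that every subsequence has a further subsequence converging to $\lambda^{\otimes r}$. Lift the measures to $X^r$ by Lemma \ref{lem:lift}. The $i$th marginal of $\mu(D, M, \sigma)$ is the uniform measure on a coset of the $|n_i|$th powers. As $\pi$ is proper, Proposition \ref{prop:cusp} shows that the lifts are tight. We pass to a subsequence along which they converge to a probability measure $\widetilde{\mu}$, and along which the splitting type of each prime is eventually constant.

Let $\mathscr{P}$ be the set of primes that eventually split. By regularity, it contains a third of each test set at every scale $t \ge B$ that is a power of two. The invariance in Lemma \ref{lem:lift} passes to the limit for $q \in \mathscr{P}$, and so does the bound of Proposition \ref{prop:cusp} on the open sets $\{\hgt > y\}$. The $i$th marginal of $\widetilde{\mu}$ is therefore $(|n_i|, \mathscr{P})$-admissible.

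Choose distinct $p, p' \in \mathscr{P}$, and let $\mu_S$ be the image of $\widetilde{\mu}$ on $X_S^r$. It is invariant under $\alpha$ and $\alpha'$, and its marginals are $G^+$-invariant by Proposition \ref{prop:marginal}. Almost every ergodic component $\eta$ of $\mu_S$ for this $\Z^2$-action is supported on a product of $G^+$-orbits. The Haar measures on these orbits are ergodic, so almost every $\eta$ has them as its marginals. We claim that such an $\eta$ is $(G^+)^r$-invariant.

Translating by a diagonal element, we may assume that $\eta$ is supported on $(X^+)^r$. Take $\mathbf{H}$, $H$, and $g$ from Theorem \ref{thm:join}, and let $\mathfrak{h} \subseteq \mathfrak{sl}_2^{\,r}$ be the Lie algebra of $\mathbf{H}$. It surjects onto each factor, as otherwise a marginal of $\eta$ would be carried by a null set. Suppose that $\mathfrak{h}$ is a proper subalgebra. Since $\mathfrak{sl}_2$ is simple, Goursat's lemma gives indices $i \ne j$ such that the projection of $\mathfrak{h}$ to these two factors is the graph of an automorphism of $\mathfrak{sl}_2$.

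The support of $\eta$ is a closed orbit of $H' = g^{-1}Hg$. It is preserved by $\alpha$, so it is also an orbit of $\alpha^{-1}H'\alpha$, and these two groups share an open subgroup. Hence $g\alpha g^{-1}$ normalizes $\mathfrak{h} \otimes \QQ_p$, and its $i$th and $j$th components preserve the graph above. This forces $\Ad(a_p^{2n_i})$ and $\Ad(a_p^{2n_j})$ to be conjugate. Their eigenvalues are $1, p^{\pm 2n_i}$ and $1, p^{\pm 2n_j}$, so $|n_i| = |n_j|$, contrary to the hypothesis.

Therefore $\mathbf{H} = G^r$. The group $(G^+)^r$ has no proper subgroup of finite index, so it is contained in $H$, and the claim follows.

It follows that $\mu_S$ is $(G^+)^r$-invariant. Its image on
\[\big(G(\Z) \backslash G(\RR)\big)^r = \big(\mathrm{PSL}_2(\Z) \backslash \mathrm{PSL}_2(\RR)\big)^r\]
is then the Haar measure, and its image on $Y^r$ is $\lambda^{\otimes r}$. \qed

\end{document}
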